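\documentclass{elsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rat}{{\mathbb Q}}
\newcommand{\comp}{{\mathbb C}}
\newcommand{\Pin}[1]{{\mathbb P}^{#1}}
\newcommand{\length}[1]{{\rm length}(#1)}
\newcommand{\brref}[1]{(\ref{#1})}

\begin{document}
\begin{frontmatter}
\title{Higher Order Embeddings by Double Adjoint Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an ample line bundle on a smooth complex projective $n$-fold $X.$ It is proved that $2K_X+mA$ is $k$-very ample for all $m\ge k+c_n,$ where $c_n$ depends only on $n.$ The dependence on $k$ is optimal, and the same bound holds for $K_X+mA$ when $-K_X$ is nef. A Reider type criterion, linear in $k,$ and a uniform bound for the arithmetic genus of curves are obtained along the way. Applications to bad zero-schemes are given.
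\end{abstract}
\end{frontmatter}

\section{Introduction}
\label{intro}
A line bundle on a smooth complex projective variety $X$ of dimension $n\ge2$ is {\it $k$-very ample} if every zero-scheme of length $k+1$ imposes independent conditions on its sections. In \cite{BDL} Besana, Di Rocco and Lanteri take this property as a hypothesis. They ask how long a zero-scheme must be in order to be {\it bad}, that is, to lie on no integral member of the linear system. Results of this kind presuppose a way of recognizing $k$-very ample line bundles.

On surfaces this is provided by the numerical criterion of Reider \cite{Rei} and Beltrametti and Sommese \cite{BS}. It implies that $K_X+(k+3)A$ is $k$-very ample for every ample $A.$ In dimension $n$ one expects the same of $K_X+(n+k+1)A.$ For $k=0$ this is Fujita's freeness conjecture \cite{Fuj}, recently proved in \cite{OAI}. For $k=1$ it is his very ampleness conjecture, for which no bound depending only on $n$ is known when $n\ge3.$

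Demailly \cite{D1,D2} and Siu \cite{Siu} showed that uniform bounds exist once $K_X$ is doubled. By \cite{D2}, $2K_X+mA$ generates jets of orders $s_1,\dots,s_p$ at any $p$ points if $m\ge2+\sum_j\binom{3n+2s_j-1}{n}.$ For $k$-very ampleness this requires $m$ of order $k^n.$ For reduced zero-schemes there are linear bounds, even for $K_X+mA,$ with slope $n$ in \cite{AS} and slope of order $\sqrt n$ in \cite[Theorem 5.4]{Han}.

The main result of this work, Theorem \ref{main}, treats arbitrary zero-schemes with the expected slope. There is a constant $c_n,$ depending only on $n,$ such that for every ample $A$
$$2K_X+mA\ \text{ is $k$-very ample for all }\ m\ge k+c_n.$$
The coefficient of $k$ cannot be lowered. A nef summand may be added, so if $-K_X$ is nef the same bound holds for $K_X+mA.$ Thus the expected statement is true, up to an additive constant, on all Fano and Calabi--Yau manifolds, see Corollary \ref{single}. The factor $2$ is not removed in general, and the value of $c_n$ given by the proof is far from optimal.

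The proof has three steps. The first is a B\'ezout inequality for the zero locus of a multiplier ideal, in which the bound is proportional to the length of the zero-scheme to be separated. It gives the following Reider type criterion, Theorem \ref{reider}: $2K_X+L$ is $k$-very ample if $L^{\dim Y}\cdot Y\ge n!\,(2n^2+4n)^n(k+1)$ for every subvariety $Y$ of positive dimension. The closest earlier results are the numerical criterion of \cite{D1} and its algebraic form in \cite{ELN}, and the argument follows their general line.

The second step, Theorem \ref{genus}, is the bound $p_a(B)\le K_X\cdot B+g_n(A\cdot B)^2$ for every integral curve $B\subset X,$ with $g_n$ depending only on $n.$ What matters here is that $K_X\cdot B$ has coefficient one.

The third step, Theorem \ref{lines}, shows that, for $k$ large and $m\ge3(k+1)/4,$ the only obstructions to $k$-very ampleness are curves of degree one. For reduced subsets of projective space, results locating special sets on curves of low degree can be found for instance in \cite{Ban}.

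The last section returns to the question of \cite{BDL}. Bad zero-schemes for $|2K_X+mA|$ are shown to have length at least of order $m^{n-1},$ uniformly in $(X,A),$ and this exponent is sharp.

\section{Notation and Background}
\label{notation}
In what follows $X$ is a smooth connected complex projective variety of dimension $n\ge2,$ and $K=K_X.$ Line bundles are written additively. The letters $A$ and $P$ always denote an ample and a nef line bundle respectively. Subvarieties are integral. We put
$$\sigma=n!\,n^n.$$
All constants depending only on $n$ are effectively computable.

A {\it curve} is a closed subscheme $B$ of pure dimension one without embedded points. It may be reducible or non-reduced. Intersection numbers with $B$ are taken with its fundamental cycle. Thus $\chi(B,F)=F\cdot B+\chi(\cO_B)$ for a line bundle $F,$ and $p_a(B)=1-\chi(\cO_B).$ The {\it number of conditions} imposed by a subscheme $Y$ on $V\subseteq H^0(X,F)$ is the rank of $V\to H^0(Y,F).$

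\begin{rem}
\label{spanned}
By the theorem of Angehrn and Siu \cite{AS}, if $L$ is an ample line bundle with $L^d\cdot Y\ge n^{2d}$ for all subvarieties $Y$ of dimension $d\ge1,$ then $K+L$ is spanned. By the cone theorem, $K+L$ is nef if $L$ is an ample $\rat$-divisor of degree at least $n+1$ on every curve. In particular $K+n^2A$ is ample and spanned, and $K+(n^2-1)A$ is nef.
\end{rem}

Seshadri constants are superadditive on nef classes and positive on ample ones. They are at least $1$ for an ample and spanned line bundle, and at least $s$ for an ample line bundle generating $s$-jets at the given point, see \cite[Section 5.1]{Laz}.

For an effective $\rat$-divisor $D$ let $\cJ(D)$ be its multiplier ideal, and let $Z(D)$ be the subscheme that it defines. For a non-zero ideal $\fa$ and an integer $q\ge1,$ Skoda's theorem and subadditivity \cite[Theorems 9.6.21 and 9.5.20]{Laz} give
\begin{equation}
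\label{skoda}
\cJ(D\cdot\fa^n)\subseteq\fa\,\cJ(D),\qquad \fa\subseteq\cJ(\fa)\subseteq\cJ(\fa^{1/q})^q.
\end{equation}
If $F$ is a line bundle and both $D$ and $F-K-D$ are ample, the vanishing theorems of Kodaira and Nadel give
\begin{equation}
\label{nadel}
H^0(X,F)\to H^0(Z(D),F)\ \text{ is onto},\qquad H^1(Z(D),F)=0.
\end{equation}

Three known lemmata are needed, and short proofs are included. The first is a form of Lech's inequality \cite{Lech}.

\begin{lem}
\label{lech}
If $\cI\subseteq\cO_X$ has finite colength, then $\length{\cO_X/\cI^q}\le q^n\,\length{\cO_X/\cI}$ for all $q\ge1.$
\end{lem}
\begin{pf}
Work in the completed local ring at a point, with a local monomial order. An ideal has the same colength as its initial ideal. The initial ideal of $\cI^q$ contains the $q$-th power of every monomial in the initial ideal of $\cI.$ These powers generate an ideal whose colength is $q^n$ times that of $\cI.$
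\end{pf}

The second is a variant of Siu's global generation theorem for multiplier ideals.

\begin{lem}
\label{generation}
Let $D$ be an effective $\rat$-divisor and $G$ a line bundle. If $G-K-D$ is ample, with Seshadri constant greater than $n$ at every point, then $G\otimes\cJ(D)$ is spanned.
\end{lem}
\begin{pf}
Let $\pi$ be the blow-up at a point $x,$ with exceptional divisor $E,$ and let $\cJ'=\cJ(D\cdot\fm_x^n).$ The class $\pi^*(G-K-D)-nE$ is nef and big. Kawamata--Viehweg vanishing on a log resolution therefore gives $H^1(X,G\otimes\cJ')=0.$ The quotient $\cJ(D)/\cJ'$ is supported at $x,$ and $\cJ'\subseteq\fm_x\cJ(D)$ by \brref{skoda}. Hence $H^0(X,G\otimes\cJ(D))$ maps onto $G\otimes\cJ(D)/\fm_x\cJ(D).$
\end{pf}

The third is the duality argument behind the curve embedding theorem of \cite{CFHR}.

\begin{lem}
\label{duality}
Let $Z$ be a projective scheme of dimension at most one, $H$ a line bundle on $Z,$ and $\xi\subseteq Z$ a zero-scheme. If $H^0(Z,H)\to H^0(\xi,H)$ is not onto, there is a curve $B\subseteq Z$ with $H\cdot B+2\chi(\cO_B)\le\length{\xi}.$
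\end{lem}
\begin{pf}
As $H^1(Z,\cI_\xi\otimes H)\ne0,$ the scheme $Z$ has dimension one and there is a non-zero map $\cI_\xi\otimes H\to\omega_Z$ to its dualizing sheaf. The sheaf $\omega_Z$ has no non-zero subsheaf of finite length. So the image $\cF$ is pure, its annihilator defines a curve $B,$ and $\cF\subseteq{\mathcal Hom}(\cO_B,\omega_Z)=\omega_B.$

The sheaves $\cF$ and $\cI_\xi\cO_B\otimes H$ are pure quotients of $\cI_\xi\otimes H$ which agree away from $\xi.$ Hence they coincide, and $\chi(\cF)\ge H\cdot B+\chi(\cO_B)-\length{\xi}.$ At each generic point of $B$ the modules $\omega_B$ and $\cO_B$ have the same length. Thus $\omega_B/\cF$ has finite length, and $\chi(\cF)\le\chi(\omega_B)=-\chi(\cO_B).$
\end{pf}

\section{Zero-schemes and subvarieties of low degree}
\label{lowdegree}
The following Proposition is the basic tool of this work. Imposing a multiplier ideal contained in the ideal of a zero-scheme uses up a volume proportional to its length, and this volume bounds the degree of the whole zero locus. The intersection computation is the one used for distinguished subvarieties in \cite{EL}.

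\begin{prop}
\label{bezout}
Let $\zeta$ be a non-empty zero-scheme of length at most $r,$ and let $M$ be an ample $\rat$-divisor with $M^n>\sigma r.$ Let $G$ be a line bundle and $0<t\le1$ a rational number such that
\begin{enumerate}
\item[a)] $G-K-M$ is ample, with Seshadri constant greater than $n$ at every point;
\item[b)] $M-tG$ is nef.
\end{enumerate}
Then there is an effective $D\sim_\rat M$ such that $\zeta\subseteq Z(D),$ the sheaf $G\otimes\cJ(D)$ is spanned, and
\begin{equation}
\label{degrees}
\sum_Y t^{\,n-\dim Y}\,m_Y\,(M^{\dim Y}\cdot Y)\le\sigma r.
\end{equation}
Here $Y$ runs over the irreducible components of $Z(D),$ and $m_Y$ is the length of $\cO_{Z(D)}$ at the generic point of $Y.$
\end{prop}
\begin{pf}
Throughout the proof $q$ is a sufficiently divisible positive integer. Let $W_q=H^0(X,qM\otimes\cI_\zeta^{nq}).$ By Lemma \ref{lech},
\begin{equation}
\label{count}
\dim W_q\ge h^0(qM)-(nq)^nr=(M^n-\sigma r)\frac{q^n}{n!}+o(q^n).
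\end{equation}
The base ideals $\fa_q$ of the $W_q$ form a graded sequence. Hence the ideals $\cJ(\fa_q^{1/q})$ increase with respect to divisibility, and they stabilize to an ideal $\cJ.$ If $D$ is $1/q$ times a general member of $|W_q|,$ then $\cJ=\cJ(D)$ by \cite[Proposition 9.2.26]{Laz}. From \brref{skoda} we get
$$\cJ\subseteq\cJ(\cI_\zeta^n)\subseteq\cI_\zeta,\qquad \fa_q\subseteq\cJ^q,$$
and $G\otimes\cJ$ is spanned by Lemma \ref{generation}.

Let $\mu:X'\to X$ be the normalized blow-up of $\cJ,$ with $\cJ\cO_{X'}=\cO_{X'}(-E).$ The class
$$R=\mu^*M-tE=\mu^*(M-tG)+t(\mu^*G-E)$$
is nef. As $\fa_q\subseteq\cJ^q$ and $t\le1,$ the space $W_q$ embeds in $H^0(X',qR).$ So \brref{count} and asymptotic Riemann--Roch give $R^n\ge M^n-\sigma r,$ that is,
$$\sigma r\ge(\mu^*M)^n-R^n=t\sum_{i=0}^{n-1}E\cdot(\mu^*M)^i\cdot R^{n-1-i}.$$
Every prime component of $E$ contributes a non-negative amount to every term of this sum.

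Let $Y$ be a component of $Z(D)$ of dimension $d,$ and let $E_Y$ be the part of $E$ whose components map onto $Y.$ Then $\mu_*(E_Y\cdot(-E)^{n-1-d})=e_Y[Y],$ where $e_Y$ is the Samuel multiplicity of $\cJ$ in $\cO_{X,Y},$ see \cite[Section 4.3]{Ful}. This ring is regular, so $e_Y\ge m_Y.$ Since $E_Y\cdot(\mu^*M)^{d+1}$ is numerically trivial, the contribution of $E_Y$ to the term $i=d$ is $t^{n-d}e_Y(M^d\cdot Y).$ Summing over $Y$ gives \brref{degrees}.
\end{pf}

If all subvarieties have large degree, \brref{degrees} forces $Z(D)$ to be finite.

\begin{thm}
\label{reider}
Let $L$ be an ample line bundle on $X$ and let $k\ge0.$ Assume that
$$L^{\dim Y}\cdot Y\ge n!\,(2n^2+4n)^n\,(k+1)$$
for every subvariety $Y\subseteq X$ of positive dimension. Then $2K+L+P$ is $k$-very ample.
\end{thm}
\begin{pf}
By Remark \ref{spanned}, $N=K+L$ is spanned and $N-L/2$ is nef. In particular $N$ is ample. Put $M=N/2,$ $G=(n+2)N$ and $t=1/(2n+4).$ Then $M=tG$ and $G-K-M=(n+\frac12)N+L,$ so a) and b) hold. For every $Y$ of dimension $d\ge1$ we have
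$$t^{n-d}M^d\cdot Y\ge t^{n-d}4^{-d}L^d\cdot Y>t^nL^d\cdot Y\ge\sigma(k+1).$$
Let $\xi$ have length $k+1.$ Taking $Y=X$ shows that Proposition \ref{bezout} applies to $\xi,$ with $r=k+1,$ and the same inequality shows that $Z(D)$ is finite. As $(2K+L+P)-K-D\equiv N/2+P$ is ample, \brref{nadel} shows that $Z(D)$ imposes independent conditions on $2K+L+P.$ So does its subscheme $\xi.$
\end{pf}

From now on we put
$$N=K+n^2A,\qquad \kappa_\theta=\sigma\Big(\frac{n+2}{\theta}\Big)^n\quad\text{for rational }0<\theta\le1.$$
The degrees of surfaces with respect to $cA$ grow like $c^2.$ Hence a multiple of $A$ of order $\sqrt r$ is enough to cut $Z(D)$ down to dimension one.

\begin{lem}
\label{tocurves}
Let $\zeta$ be a non-empty zero-scheme of length at most $r,$ and let $c$ be a positive integer with $c^2>\kappa_\theta r.$ Put $M=\theta N+cA$ and $G=(n+2)N+cA.$ There is an effective $D\sim_\rat M$ such that
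\begin{enumerate}
\item[i)] $\zeta\subseteq Z(D)$ and $G\otimes\cJ(D)$ is spanned;
\item[ii)] $\dim Z(D)\le1,$ and $M\cdot B\le\kappa_\theta r$ for every curve $B\subseteq Z(D).$
\end{enumerate}
\end{lem}
\begin{pf}
Let $t=\theta/(n+2).$ Then $G-K-M=(n+1-\theta)N+n^2A$ and $M-tG=(1-t)cA,$ so a) and b) hold. If $\dim Y=d\ge2,$ then $t^{n-d}M^d\cdot Y\ge t^nc^2>\sigma r.$ Thus Proposition \ref{bezout} applies, and ii) follows from \brref{degrees}.
\end{pf}

\section{The genus of curves}
\label{curves}
The class $K+\theta N+cA$ is not integral, and rounding it up on $X$ would cost a whole copy of $K.$ The next Lemma allows the rounding to be done on the curve instead. Its proof is the perturbation technique of Kawamata and Shokurov.

\begin{lem}
\label{filtration}
Let $D$ be an effective and ample $\rat$-divisor with $\dim Z(D)\le1.$ There is a finite decreasing chain of ideals from $\cO_X$ to $\cJ(D)$ in which every successive quotient either has finite length or is of the form $\nu_*\cE.$ Here $\nu:\tilde\Gamma\to\Gamma$ is the normalization of an integral curve $\Gamma\subseteq Z(D),$ and $\cE$ is a vector bundle on $\tilde\Gamma$ such that
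$$H^1(\tilde\Gamma,\cE\otimes\cL)=0\quad\text{for every line bundle $\cL$ with }\deg\cL\ge(K+D+A)\cdot\Gamma.$$
\end{lem}
\begin{pf}
Let $\mu:X'\to X$ be a log resolution of $D$ obtained by smooth blow-ups. Let $E_j$ be the exceptional divisors together with the components of $\mu^*D.$ Choose small positive rationals $p_j$ with $\mu^*A-\sum p_jE_j$ ample, and put $R=\mu^*D+\sum p_jE_j.$ Taking the $p_j$ small and general, we may assume that $\lfloor R\rfloor=\lfloor\mu^*D\rfloor,$ and that for each $0<s\le1$ at most one coefficient of $sR$ is an integer. For such $s$ the class
$$\mu^*(D+A)-sR=(1-s)\mu^*(D+A)+s\Big(\mu^*A-\sum p_jE_j\Big)$$
is ample.

The ideals $\mu_*\cO_{X'}(K_{X'/X}-\lfloor sR\rfloor),$ $0\le s\le1,$ decrease from $\cO_X$ to $\cJ(D).$ They can change only at the finitely many values of $s>0$ for which some component $E$ has an integral coefficient in $sR.$ Fix such an $s.$ Relative Kawamata--Viehweg vanishing gives $R^1\mu_*\cO_{X'}(K_{X'/X}-\lfloor sR\rfloor)=0.$ Hence the corresponding quotient is $\mu_*\cO_E(\Theta),$ where
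$$\Theta=(K_{X'/X}+E-\lfloor sR\rfloor)|_E.$$
This sheaf is torsion free on $\mu(E)$ and supported in $Z(D).$ If it is not zero, $\mu(E)$ is therefore a point or an integral curve $\Gamma\subseteq Z(D).$

In the second case $E\to\Gamma$ factors through a map $f:E\to\tilde\Gamma,$ and we take $\cE=f_*\cO_E(\Theta).$ For $\cL$ as in the statement,
$$\Theta+f^*\cL\equiv K_E+\{sR\}|_E+\big(\mu^*(D+A)-sR\big)|_E+f^*\big(\cL-\nu^*(K+D+A)\big).$$
The fractional part $\{sR\}$ does not contain $E$ and restricts to a divisor with simple normal crossings. The third summand is ample and the fourth is nef. Kawamata--Viehweg vanishing gives $H^1(E,\Theta+f^*\cL)=0,$ and $H^1(\tilde\Gamma,\cE\otimes\cL)$ injects into this group.
\end{pf}

Two estimates follow. In the second a definite fraction of the degree is gained. Its proof combines a form of subadjunction, cf.\ \cite{Kaw}, with a weak inequality of Wilf type between the conductor and the $\delta$-invariant. For related local inequalities see \cite{DM}.

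\begin{prop}
\label{estimates}
Let $D$ be as in Lemma \ref{filtration} and let $B\subseteq Z(D)$ be a curve. Then
\begin{enumerate}
\item[i)] $-\chi(\cO_B)\le(K+D+2A)\cdot B;$
\item[ii)] if $B$ is integral, $p_a(B)\le(1-2^{-n})\big((K+D+A)\cdot B+2\big).$
\end{enumerate}
\end{prop}
\begin{pf}
As $\dim Z(D)\le1,$ line bundles lift from the reduced scheme to $Z(D).$ So there is a line bundle $\cL$ on $Z(D)$ of degree $\lceil(K+D+A)\cdot\Gamma\rceil$ on each integral curve $\Gamma\subseteq Z(D).$ Lemma \ref{filtration} gives $H^1(Z(D),\cL)=0,$ hence $H^1(B,\cL)=0.$ Therefore $-\chi(\cO_B)\le\cL\cdot B\le(K+D+2A)\cdot B,$ which is i).

To prove ii), let $\nu:\tilde B\to B$ be the normalization, $g$ its genus, and $\delta=p_a(B)-g$ the length of $\nu_*\cO_{\tilde B}/\cO_B.$ Take the last ideal of the chain which is not contained in $\cI_B,$ and let $\fg\ne0$ be its image in $\cO_B.$ Then $\fg$ is a quotient of one of the sheaves $\nu_*\cE,$ necessarily with $\Gamma=B.$ The map $\nu_*\cE\to\fg\subset\comp(B)$ is $\comp(B)$-linear at the generic point, and thus it is $\cO_{\tilde B}$-linear. It follows that $\fg=\nu_*\cO_{\tilde B}(-\Delta)$ for an effective divisor $\Delta,$ and that $H^1(\tilde B,\cL(-\Delta))=0$ whenever $\deg\cL\ge(K+D+A)\cdot B.$ This vanishing fails for $\cL=K_{\tilde B}+\Delta,$ so
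\begin{equation}
\label{subadj}
2g+\deg\Delta<(K+D+A)\cdot B+2.
\end{equation}

We have $\fg^2=\nu_*\cO_{\tilde B}(-2\Delta).$ Hence $\cO_B/\fg$ has length $\deg\Delta-\delta$ and $\cO_B/\fg^2$ has length $2\deg\Delta-\delta.$ Lemma \ref{lech}, applied to the preimage of $\fg$ in $\cO_X,$ gives
$$\deg\Delta\le2\deg\Delta-\delta\le2^n(\deg\Delta-\delta).$$
Thus $\delta\le(1-2^{-n})\deg\Delta,$ and $p_a(B)=g+\delta\le(1-2^{-n})(2g+\deg\Delta).$ Now use \brref{subadj}.
\end{pf}

The gain in ii) pays for the multiple of $K$ contained in $D.$

\begin{thm}
\label{genus}
There is a positive integer $g_n,$ depending only on $n,$ such that every integral curve $B\subset X$ satisfies
$$p_a(B)\le K\cdot B+g_n\,(A\cdot B)^2.$$
\end{thm}
\begin{pf}
Put $a=A\cdot B,$ $e=N\cdot B,$ $\theta=2^{-n-1}$ and $\kappa=\kappa_\theta.$ Let $c$ be the least integer greater than $\kappa a+\sqrt{\kappa(n+3)e},$ and let $r=(n+2)e+ca+1.$ Then
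$$c^2>\kappa ca+\kappa(n+3)e\ge\kappa r.$$
Apply Lemma \ref{tocurves} to a set of $r$ smooth points of $B.$ As $r>G\cdot B,$ every section of $G\otimes\cJ(D)$ vanishes on $B.$ This sheaf is spanned, so $B\subseteq Z(D).$

Since $(K+D+A)\cdot B\le(1+\theta)e+ca,$ Proposition \ref{estimates}, ii) gives
$$p_a(B)\le(1-2\theta)(1+\theta)e+ca+2\le(1-\theta)e+ca+2.$$
On the other hand
$$ca\le(\kappa+1)a^2+a\sqrt{\kappa(n+3)e}\le\theta e+\Big(\kappa+1+\frac{\kappa(n+3)}{4\theta}\Big)a^2.$$
The statement follows, because $e=K\cdot B+n^2a.$
\end{pf}

\section{Double adjoint bundles and higher order embeddings}
\label{embeddings}
We first show that long zero-schemes can fail to be separated only because of curves of degree one. Lemma \ref{tocurves} is used twice: once to find a curve and bound its degrees, and once more, with a small $\theta,$ to bound its genus.

\begin{thm}
\label{lines}
There is a positive integer $\ell_n,$ depending only on $n,$ with the following property. Let $\ell\ge\ell_n$ and $m\ge3\ell/4$ be integers, and let $H=2K+mA+P.$ If a zero-scheme $\xi$ of length at most $\ell$ does not impose independent conditions on $H^0(X,H),$ then $X$ contains an integral curve $B$ with
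$$A\cdot B=1\qquad\text{and}\qquad H\cdot B\le2p_a(B)-2+\ell.$$
\end{thm}
\begin{pf}
Below, ``$\ell$ is large'' means that $\ell$ exceeds a constant depending only on $n.$ We may assume that $H=2N+(m-2n^2)A+P$ is nef.

{\it Step} 1. Let $c_1$ be the least integer greater than $\sqrt{\kappa_1\ell}.$ Lemma \ref{tocurves}, applied to $\xi$ with $\theta=1$ and $r=\ell,$ gives a divisor $D_1\sim_\rat N+c_1A.$ As $\ell$ is large, $H-K-D_1\equiv(m-n^2-c_1)A+P$ is ample. By \brref{nadel}, $\xi$ does not impose independent conditions on $H^0(Z(D_1),H).$ Lemma \ref{duality} provides a curve $B\subseteq Z(D_1)$ with
\begin{equation}
\label{failure}
H\cdot B+2\chi(\cO_B)\le\ell.
\end{equation}
By Lemma \ref{tocurves}, ii),
\begin{equation}
\label{Ndegree}
N\cdot B\le D_1\cdot B\le\kappa_1\ell.
\end{equation}
Proposition \ref{estimates}, i), together with \brref{failure}, gives
$$m\,A\cdot B\le\ell+2(D_1+2A)\cdot B\le(1+6\kappa_1)\ell.$$
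Hence $A\cdot B\le a,$ where $a=2(1+6\kappa_1)$ depends only on $n.$

{\it Step} 2. Put $\theta=1/(10\kappa_1)$ and $r=a((n+2)\kappa_1+2)\ell.$ Let $c_2$ be the least integer greater than $\sqrt{\kappa_\theta r},$ and let $G=(n+2)N+c_2A.$ Then $c_2\ge c_1,$ and $c_2$ is bounded by $\sqrt\ell$ times a constant depending only on $n.$ As $\ell$ is large, we have
\begin{equation}
\label{large}
ac_2\le\ell,\qquad 2c_2+4\le\ell/20.
\end{equation}
The class $G-K-D_1\equiv nN+(n^2+c_2-c_1)A$ is ample. By \brref{nadel} we get $H^1(Z(D_1),G)=0,$ hence $H^1(B,G)=0.$ Also $\chi(\cO_B)\le\ell/2$ by \brref{failure}. Therefore
$$h^0(B,G)=G\cdot B+\chi(\cO_B)\le(n+2)\kappa_1\ell+\ell+\ell/2\le r/a.$$

We claim that there is a non-empty zero-scheme $\zeta\subset B,$ of length at most $r,$ on which no non-zero section of $G|_B$ vanishes. Let $s$ be a non-zero section. As $B$ has no embedded points, $s$ is non-zero at the generic point of some component $\Gamma.$ Let $m_\Gamma\le a$ be the multiplicity of $B$ along $\Gamma.$ The zero-scheme $B'\subset B$ of $s$ has smaller multiplicity along $\Gamma.$ Near a general point of $\Gamma,$ a smooth hypersurface transversal to $\Gamma$ cuts $B$ in length $m_\Gamma$ and $B'$ in smaller length. So $s$ does not vanish on a subscheme of $B$ of length at most $a.$ Adding such subschemes one at a time, at distinct points, proves the claim after at most $h^0(B,G)$ steps. If $h^0(B,G)=0,$ take any point of $B.$

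Apply Lemma \ref{tocurves} to $\zeta,$ obtaining $D_2\sim_\rat\theta N+c_2A.$ Every section of $G\otimes\cJ(D_2)$ vanishes on $\zeta,$ and hence on the scheme $B.$ This sheaf is spanned, so $B\subseteq Z(D_2).$ Proposition \ref{estimates}, i) and \brref{Ndegree} now give
$$-\chi(\cO_B)\le K\cdot B+\ell/10+(c_2+2)A\cdot B.$$
Substituting in \brref{failure} we obtain $(m-2c_2-4)A\cdot B\le6\ell/5.$ By \brref{large}, $m-2c_2-4\ge7\ell/10.$ Thus $A\cdot B=1.$ It follows that $B$ is irreducible and generically reduced, hence integral, and \brref{failure} is the required inequality.
\end{pf}

The main result is obtained by combining this with the genus bound.

\begin{thm}
\label{main}
For every $n\ge2$ there is an integer $c_n$ with the following property. Let $X$ be a smooth complex projective $n$-fold, $A$ an ample line bundle and $P$ a nef line bundle on $X.$ Then, for every $k\ge0,$
$$2K_X+mA+P\ \text{ is $k$-very ample for all }\ m\ge k+c_n.$$
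\end{thm}
\begin{pf}
Let $c_n=\ell_n+2g_n$ and $\ell=\max\{k+1,\ell_n\},$ so that $m\ge\ell+2g_n.$ Suppose that $H=2K+mA+P$ is not $k$-very ample, and let $B$ be the curve given by Theorem \ref{lines}. By Theorem \ref{genus},
$$2K\cdot B+m\le H\cdot B\le2p_a(B)-2+\ell\le2K\cdot B+2g_n-2+\ell,$$
which is a contradiction.
\end{pf}

\begin{cor}
\label{single}
Let $k\ge0.$
\begin{enumerate}
\item[i)] If $\tau$ is an integer such that $\tau A-K$ is nef, then $K+mA$ is $k$-very ample for $m\ge k+c_n+\tau.$ In particular, if $-K$ is nef, this holds for $m\ge k+c_n.$
\item[ii)] If $K$ is ample, then $mK$ is $k$-very ample for $m\ge k+c_n+2.$
\end{enumerate}
\end{cor}
\begin{pf}
Take $P=\tau A-K$ in i), and $A=K,$ $P=0$ in ii).
\end{pf}

The following example shows that the dependence on $k$ is optimal.

\begin{exmp}
\label{sharp}
Let $(X,A)=(\Pin{n},\cO_{\Pin{n}}(1)).$ Restriction to a line shows that $2K+mA$ is $k$-very ample only if $m\ge k+2n+2,$ and that $K+mA$ is $k$-very ample only if $m\ge k+n+1.$ Hence the coefficient of $k$ cannot be lowered in Theorem \ref{main} or in Corollary \ref{single}, i). Taking $L=mA$ shows that the hypothesis of Theorem \ref{reider} must grow at least linearly with $k.$
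\end{exmp}

\begin{rem}
The second copy of $K$ is used in two ways. It allows $D$ to contain a fraction of $N,$ which gives condition b) of Proposition \ref{bezout}. It also absorbs the term $2p_a(B)$ in Theorem \ref{lines}. Removing it would give, for $k=1,$ a uniform bound in Fujita's very ampleness conjecture.
\end{rem}

\section{Bad loci}
\label{bad}
Let $H$ be an ample line bundle spanned by $V\subseteq H^0(X,H).$ Following \cite{BDL}, a zero-scheme $\xi$ is {\it bad} if some member of $|V|$ contains it and no such member is integral. The least length of a bad zero-scheme is denoted by $b(X,V),$ or by $b(X,H)$ for the complete system. It is infinite if there is no bad zero-scheme. The next Lemma is a variant of the Bertini argument of \cite{BDL} which does not need the suitability assumption made there.

\begin{lem}
\label{divisor}
If $\xi$ is bad, some prime divisor imposes at most $\length{\xi}+1$ conditions on $V.$
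\end{lem}
\begin{pf}
The space $W\subseteq V$ of sections vanishing on $\xi$ is non-zero and has codimension at most $\length{\xi}.$ A fixed component of $|W|$ imposes no condition on $W.$ If there is no fixed component, Bertini's theorems show that $|W|$ maps $X$ onto a curve. Then a component of a general fibre is a prime divisor imposing one condition on $W.$
\end{pf}

\begin{thm}
\label{badbound}
There is an integer $m_n,$ depending only on $n,$ such that the following holds for $m>m_n$ and $H=2K+mA+P.$ Every subvariety of dimension $d\ge1$ imposes at least $(m-m_n)^d/(4^n\sigma)$ conditions on $H^0(X,H).$ Consequently
$$b(X,H)\ge\frac{(m-m_n)^{n-1}}{4^n\,n!\,n^n}-1.$$
\end{thm}
\begin{pf}
Let $m_n=\binom{5n+1}{n}+c_n$ and $H_1=2K+m_nA.$ By Theorem \ref{main}, $H$ and $H_1$ are very ample and $H_1$ generates $(4n+1)$-jets at every point. Put $c=m-m_n,$ $M=\frac14(H_1+P)+cA,$ $G=H$ and $t=\frac14.$ Then
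$$G-K-M=\tfrac14H_1+\tfrac12m_nA+\tfrac34P,\qquad M-tG=\tfrac34cA,$$
so conditions a) and b) of Proposition \ref{bezout} hold.

Let $F$ be a subvariety of dimension $d$ imposing $r$ conditions, and choose $r$ points of $F$ imposing the same conditions. If $M^n\le\sigma r,$ then $c^d\le\sigma r$ and we are done. Otherwise apply Proposition \ref{bezout} to these points. Every section of $H\otimes\cJ(D)$ vanishes on $F,$ so $F$ lies in a component $Y$ of $Z(D).$ Then \brref{degrees} gives $4^{-n}c^d\le\sigma r.$ The last assertion follows from Lemma \ref{divisor}.
\end{pf}

\begin{exmp}
On $(\Pin{n},\cO_{\Pin{n}}(1))$ we have $2K+mA=\cO_{\Pin{n}}(e),$ with $e=m-2n-2.$ If $e\ge2,$ a general set of $\binom{e+n-1}{n-1}$ points of a hyperplane is bad. So the exponent $n-1$ in Theorem \ref{badbound} is sharp.
\end{exmp}

For an arbitrary $k$-very ample line bundle, \cite{BDL} gives $b\ge n+k-1$ when $n\ge4$ and $k\ge2,$ under the suitability assumption. Lemma \ref{divisor}, combined with the catalecticant bound of Bernardi and Ranestad \cite{BR}, gives a bound which is asymptotic to $2^{n-2}k$ for fixed $n.$

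\begin{prop}
Let $H$ be an ample and $k$-very ample line bundle, and let $s\ge0$ be an integer with $2\binom{n-1+s}{n-1}\le k+1.$ Then $b(X,H)\ge\binom{n+2s}{n-1}-1.$
\end{prop}
\begin{pf}
Let $(\cO,\fm)$ be the local ring of a prime divisor at a smooth point, and trivialize $H$ there. By Lemma \ref{divisor} it is enough to show that $H^0(X,H)$ maps onto $\cO/\fm^{2s+2}.$ If not, there is a non-zero linear form $\lambda$ on $\cO$ vanishing on $\fm^{2s+2}$ and on all sections. The kernel of the bilinear form $\lambda(fg)$ is an ideal $I\subseteq\ker\lambda,$ and the induced form on $\cO/I$ is non-degenerate. The image of $\fm^{s+1}$ in $\cO/I$ is isotropic and has codimension at most $\binom{n-1+s}{n-1}.$ Hence $\cO/I$ has length at most $k+1.$ The zero-scheme defined by $I$ does not impose independent conditions on $H,$ a contradiction.
\end{pf}

\end{document}
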